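\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\RH}{\mathbf R\mathcal Hom_p}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
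\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Zero-dimensional $\DT_4$ invariants of orbifolds]
{Zero-dimensional Donaldson-Thomas invariants\\ of Calabi-Yau 4-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao and Kool predicted that the tautological invariants of Hilbert schemes of
points on a smooth Calabi-Yau 4-fold are given by a power of the MacMahon
function. This is now a theorem. We extend it to projective Calabi-Yau 4-folds
with arbitrary quotient singularities. The orbifold Hilbert schemes are always
orientable, and the generating series is a product over the strata. Each factor
is the Donaldson-Thomas series of a three-dimensional slice, raised to a
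Chern-Schwartz-MacPherson number of the stratum.

We also prove an equivariant formula for $[\C^4/G]$, for every finite abelian
$G\subset SL_4$. It expresses a weighted count of coloured solid partitions
through coloured plane partitions, up to a factor with polynomial coefficients
which is trivial exactly when $G$ fixes a nonzero vector.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

Let $X$ be a smooth projective Calabi-Yau 4-fold with a line bundle $L$.
Cao and Kool \cite{CK} conjectured that, for suitable orientations,
\begin{equation}\label{eq:CK}
\sum_{n\geqslant0}q^n\int_{[\Hilb^n(X)]^{\vir}}e(L^{[n]})
=M(-q)^{\int_Xc_1(L)c_3(X)},\qquad M(q)=\prod_{n\geqslant1}(1-q^n)^{-n}.
\end{equation}
They proved this modulo $q^4$ when $L$ has a smooth divisor, and proved a toric
analogue for smooth toric divisors. Park \cite{Pa} obtained all orders when $L$
has a smooth connected divisor; see also Cao-Qu \cite{CQ}. Bojko \cite{Bo}
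deduced the general case from a wall-crossing formula, since established by
Bojko-Kuhn-Liu-Thimm \cite{BKLT}. The toric analogue is a theorem of
Kool-Rennemo \cite{KR} and Cao-Zhao-Zhou \cite{CZZ}.

Much less is known in the presence of singularities. Invariants of $[\C^4/G]$
were studied by Bonelli-Fasola-Tanzini-Zenkevich \cite{BFTZ},
Cao-Kool-Monavari \cite{CKM} and Szabo-Tirelli \cite{ST}. The last two papers
propose closed formulae for $\Z_r\subset SL_2$ and $\Z_2\times\Z_2\subset SO_3$,
and Liu \cite{Liu} proved the cohomological formula for $\Z_r$. We know of no
earlier formula for compact singular $X$.

In this paper we extend \eqref{eq:CK} to all quotient singularities. The
stabilizers need not be abelian or satisfy a condition on ages, and $X$ need
not have a crepant resolution.

\subsection{The compact case}

By an \emph{orbifold} we mean a smooth separated Deligne-Mumford stack $\X$
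over $\C$, with quasi-projective coarse space $X$, such that each stabilizer
$G_x$ acts on the tangent space $T_x$ faithfully and with determinant one. It is
\emph{Calabi-Yau} if it carries a nowhere vanishing volume form. Every
quasi-projective variety with quotient singularities and trivial canonical sheaf
is the coarse space of a Calabi-Yau orbifold.

For a numerical class $\alpha$ of zero-dimensional sheaves, let
$\Hilb^\alpha(\X)$ be the scheme of closed substacks $Z$ with $[\oO_Z]=\alpha$
\cite{OS}. We use formal variables $q^\alpha$, and write $q$ for the variable of
a general point. A vector bundle $E$ on $\X$ has a tautological bundle
$E^{[\alpha]}$ with fibres $H^0(\X,E|_Z)$.

\begin{defi}
Let $\X$ be a projective Calabi-Yau 4-orbifold and $L$ a line bundle on $X$.
Given orientations, put
\[
\DT_4(\X,L)=\sum_\alpha q^\alpha\int_{[\Hilb^\alpha(\X)]^{\vir}}e(L^{[\alpha]}).
\]
The real virtual dimension is $2\chi(\alpha)-\chi(\alpha,\alpha)$ and
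$L^{[\alpha]}$ has rank $\chi(\alpha)$, so only classes with
$\chi(\alpha,\alpha)=0$ contribute.
\end{defi}

The answer is built from three-dimensional series. For a finite group
$G\subset SL(W)$ with $\dim W=3$, put
\[
\sZ_G=\sum_R\eps(R)\,\chi\big(\Hilb^R([W/G]),\nu\big)\,q^R .
\]
Here $R$ runs over the representations of $G$, $\nu$ is the Behrend function
\cite{Be}, and $\eps(R)=\pm1$ is an explicit sign (Definition \ref{def:eps}).
The sign is $1$ if every element of $G$ fixes a nonzero vector. For trivial $G$
we have $\sZ_G=M(-q)$ \cite{BF2}.

The \emph{strata} of $X$ are the connected components of the loci on which
$(G_x,T_x)$ is constant up to isomorphism. Let $S$ be a stratum of positive
dimension and $x\in S$. Then $T_x=W\oplus\C$ with $G_S:=G_x\subset SL(W)$.
Regarding representations of $G_x$ as sheaves supported at $x$ turns $\sZ_{G_x}$
into a series $\sZ_S$ in the $q^\alpha$, independent of $x$. Choose a resolution
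$\widetilde S$ of the closure of $S$ such that $\Delta=\widetilde S\setminus S$
is a simple normal crossing divisor, and put
\[
e_S(L)=\int_{\widetilde S}c_1(L)\,
c_{\dim S-1}\big(T_{\widetilde S}(-\log\Delta)\big)\in\Z .
\]
This is the degree of $L$ on the Chern-Schwartz-MacPherson class of $S$.

\begin{thm}[Sections \ref{sec:or} and \ref{sec:proof}]\label{thm:main}
Let $\X$ be a connected projective Calabi-Yau 4-orbifold. Every
$\Hilb^\alpha(\X)$ is orientable, and there are orientations such that, for all
line bundles $L$ on $X$,
\[
\DT_4(\X,L)=\prod_{\dim S>0}\sZ_S^{\;e_S(L)} .
\]
The exponents satisfy
$\sum_{\dim S>0}e_S(L)/|G_S|=\int_\X c_1(L)c_3(\X)$.
\end{thm}

For smooth $X$ this is \eqref{eq:CK}, and our proof uses no wall-crossing.
Along a two-dimensional stratum, $G_S\subset SL_2$ corresponds to an ADE root
system $\Phi_S$ of some rank $k_S$, whose simple roots are the nontrivial
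irreducible representations. Inserting the formula of Gholampour-Jiang
\cite{GJ},
\[
\sZ_S=M(-q)^{k_S+1}\prod_{\beta\in\Phi_S}\prod_{n\geqslant1}
\big(1-q^\beta(-q)^n\big)^{-n},
\]
gives the following.

\begin{cor}
If $X$ has no one-dimensional strata, then
\[
\DT_4(\X,L)=M(-q)^{\int_\X c_1(L)c_3(\X)+\sum_S(k_S+1-\frac1{|G_S|})e_S(L)}
\prod_S\prod_{\beta\in\Phi_S}\prod_{n\geqslant1}
\big(1-q^\beta(-q)^n\big)^{-n\,e_S(L)},
\]
where $S$ runs over the two-dimensional strata. In particular, for isolated
quotient singularities $\DT_4(\X,L)=M(-q)^{\int_\X c_1(L)c_3(\X)}$.
\end{cor}

As proposed in \cite{CK} and carried out for smooth $X$ in \cite{Pa}, we reduce
to a divisor. Two further ingredients are needed. The first is a construction of
orientations with controlled signs along every divisor (Theorem \ref{thm:or}).
The second extends the degree zero formula of \cite{MNOP,LP,Li} to all
projective 3-orbifolds in the above sense (Theorem \ref{thm:three}). Its proof
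combines the cosections of Kiem-Li \cite{KL} and Behrend's microlocal theory
\cite{Be} with radial vector fields in the manner of M.-H.~Schwartz.

\subsection{The toric case}

Let $T=\{t_1t_2t_3t_4=1\}$ act on $V=\C^4$ with tangent weights
$\lambda_1,\dots,\lambda_4$, so that $\sum\lambda_i=0$. Let $G\subset T$ be
finite, and let $L$ be the trivial line bundle with an additional equivariant
weight $m$. Torus localization defines a series
$\mathsf V_G(m)=\DT_4([V/G],L)$, indexed by representations $R$ of $G$. In this
case $\chi(R,R)=\sum_k(-1)^k\dim\Hom_G(R,\Lambda^kV\otimes R)$.

Let $G_i\subset G$ be the subgroup fixing the $i$-th axis pointwise and put
$r_i=[G:G_i]$. Let $\sZ_i$ be obtained from $\sZ_{G_i}$ by inducing
representations from $G_i$ to $G$.

\begin{thm}[Section \ref{sec:toric}]\label{thm:toric}
For every finite $G\subset T$ and the orientations of Theorem \ref{thm:or},
\[
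\mathsf V_G(m)=\mathsf P_G\cdot\prod_{i=1}^4\sZ_i^{\;m/(r_i\lambda_i)},
\qquad \mathsf P_G=1+\sum_{\chi(R,R)>0}p_R\,q^R,
\]
where $p_R$ is a homogeneous polynomial in $m$ and the $\lambda_i$, of degree
$\frac12\chi(R,R)$ and divisible by $m$. The coefficient of $q^R$ in
$\mathsf V_G(m)$ equals that in $\prod_i\sZ_i^{m/(r_i\lambda_i)}$ whenever
$\chi(R,R)\leqslant0$. Moreover $\mathsf P_G=1$ if and only if $V^G\neq0$.
\end{thm}

Together with Young's formulae \cite{Yo}, this recovers Liu's formula and gives
a product formula for $\Z_2\times\Z_2$. When $V^G=0$ we do not have a closed
expression for $\mathsf P_G$.

\subsection{Application to counting coloured solid partitions}

The series $\mathsf V_G(m)$ is a weighted sum over solid partitions. In Section
\ref{sec:app} we show that each $\sZ_i$ is the unweighted count of coloured plane
partitions, after changing the signs of some variables. We deduce an orbifold
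version of Nekrasov's exponential formula \cite[App.~B]{CK}.

\section{The compact case}

\subsection{Review of $\DT_4$ invariants}\label{sec:review}

For a complex vector space $E$ with a non-degenerate quadratic form, let
$\Or(E)$ be the set of the two orientations of a positive real form $E_+$.
We call a half-dimensional isotropic subspace $\Lambda$ \emph{Lagrangian}. It
projects isomorphically to $E_+$, so its complex orientation gives
$[\Lambda]\in\Or(E)$. We have
\begin{equation}\label{eq:lag}
[\Lambda']=(-1)^{\dim\Lambda/(\Lambda\cap\Lambda')}[\Lambda].
\end{equation}
Orientations multiply under orthogonal sums, and only the order of the
odd-dimensional summands matters. If $K\subset E$ is isotropic, then
$E\cong(K\oplus K^*)\oplus K^\perp/K$, and $[K]$ identifies $\Or(K^\perp/K)$ with
$\Or(E)$. Thus, for a self-dual complex of vector bundles, the orientations of
the middle cohomology groups of the fibres form a double cover. This is the usual
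orientation cover, and an \emph{orientation} is a continuous section of it.

We use the following facts from \cite[Sect.~3, 4]{OT} and \cite[Sect.~1]{Pa}.
Chow groups have rational coefficients. Let $\M$ be a quasi-projective scheme
with an oriented 3-term symmetric obstruction theory of even rank. Its virtual
tangent complex has a self-dual resolution $E_0\to E\to E_0^*$. Let
$\mathfrak Q\subset[E/E_0]$ be the stack of isotropic vectors in
$\ker(E\to E_0^*)$. For closed $\M'\subset\M$ there are maps
\[
\sqrt{0^!}:A_*(\mathfrak Q|_{\M'})\to A_*(\M'),
\]
which commute with push-forward and refined Gysin maps. If the intrinsic normal
cone $\mathfrak C_\M$ lies in $\mathfrak Q$, then
$[\M]^{\vir}=\sqrt{0^!}\,[\mathfrak C_\M]$. If $\Lambda\subset E|_{\M'}$ is a
Lagrangian subbundle containing the image of $E_0$, and
$p_\Lambda:[\Lambda/E_0]\to\M'$ is the projection, then
\begin{equation}\label{eq:sqrt}
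\sqrt{0^!}\circ p_\Lambda^*=\pm\,\mathrm{id},
\end{equation}
where the sign compares $[\Lambda]$ with the orientation. In odd rank the
virtual class is zero.

\subsection{Preparation on deformation and obstruction theories}

Let $\X$ be an orbifold of dimension $d\in\{3,4\}$, let $\M=\Hilb^\alpha(\X)$,
and let $p:\X\times\M\to\M$ be the projection. The derived moduli scheme
$\mathbf M$ of surjections $\oO_\X\to\oO_Z$ has truncation $\M$ and tangent
complex $\mathbb P=\RH(I_Z,\oO_Z)$. Put $\mathbb T=\tau_{\leqslant d-2}\mathbb P$.
The next lemma is the family version of \cite[Lem.~2.6, 3.4]{CK}.

\begin{lem}\label{lem:trunc}
There is a vector bundle $U$ such that
\[
\mathbb P\cong\mathbb T\oplus U[1-d],\qquad
\RH(\oO_Z,\oO_Z)\cong\oO^{[\alpha]}\oplus\mathbb T[-1]\oplus U[-d].
\]
If $\X$ is projective, then $\mathbb T\cong\RH(I_Z,I_Z)_0[1]$, compatibly with
the obstruction theories and, in the Calabi-Yau case and up to sign, with Serre
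duality.
\end{lem}

\begin{proof}
The equality $\Hom(\oO_Z,\oO_Z)=\mathbf R\Gamma(\oO_Z)$ holds in families, so
$\RH(\oO_Z,\oO_Z)\cong\oO^{[\alpha]}\oplus\mathbb P[-1]$. By Serre duality,
$\RH(\oO_Z,\oO)=U[-d]$ for a vector bundle $U$, which maps isomorphically onto
the top cohomology of $\RH(\oO_Z,\oO_Z)$. This gives the splittings. In the
projective case, the sequence $I_Z\to\oO\to\oO_Z$ gives a triangle
\[
\RH(\oO_Z,\oO)[1]\to\mathbb P\to\RH(I_Z,I_Z)_0[1],
\]
which yields the last isomorphism. Its second arrow is the trace-free part of
the derivative of $(\oO\to\oO_Z)\mapsto I_Z$, so it respects obstruction
theories. The pairings agree by cyclicity of the trace.
\end{proof}

We use $\mathbb T$ as virtual tangent complex also when $\X$ is not projective.
Its tangent and obstruction spaces are $\Ext^1(\oO_Z,\oO_Z)$ and
$\Ext^2(\oO_Z,\oO_Z)$, and it depends only on an \'etale neighbourhood of $Z$.

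Now let $\X$ be a Calabi-Yau 4-orbifold. A \emph{chart} at $x$ identifies an
analytic neighbourhood of $x$ with one of the origin in $[V/G]$, where $V=T_x$
and $G=G_x$, so that the volume form becomes constant. Charts exist. Indeed, in
linearizing coordinates write the volume form as $\sum_ku_k\,dx$, with $u_k$
homogeneous of degree $k$. It is the pull-back of $dx$ under the equivariant map
$x\mapsto h(x)x$, where $h^4=\sum_ku_k/(1+k/4)$. Note that this map preserves
linear subspaces.

For a representation $R$ of $G$, consider the graded algebra
\[
A_R^k=(\Lambda^kV\otimes\End R)^G,\qquad (a,a')=\tr(aa')\in\Lambda^4V=\C .
\]
A zero-dimensional sheaf $F$ on $[V/G]$ of class $R$ is given by $B\in A_R^1$
with $B^2=0$, that is, by four commuting operators. By the Koszul resolution,
$\mathbf R\!\Hom(F,F')$ is computed, also in families, by the differential
\[
d_{B,B'}\,a=B'a-(-1)^kaB\qquad(a\in A_R^k),
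\]
and the pairing induces Serre duality up to a constant. The identity
$(B^2,B^2)=0$ shows that the intrinsic normal cone is isotropic. So Section
\ref{sec:review} applies to $\Hilb^\alpha(\X)$ once it is oriented; compare
\cite{CKM}.

Write $\Or(F)=\Or(\Ext^2(F,F))$. In a chart, the cover formed by these sets is
constant, with fibre
\[
O_R:=\Or(A_R^2).
\]
This set depends only on the isomorphism class of $R$, because $\Aut_G(R)$ is
connected. On the Hilbert scheme, $\mathbb T$ is locally
$A^1_R/dA^0_R\to A^2_R\to(A^1_R/dA^0_R)^*$. Hence its orientation cover is
$Z\mapsto\Or(\oO_Z)$.

Finally we define the sign $\eps$. Let $G\subset SL(W)$ be finite, with
$\dim W=3$. The representation ring $R(G)$ carries the skew-symmetric Euler form
\begin{equation}\label{eq:euler}
\langle R,R'\rangle=\sum_k(-1)^k\dim\Hom_G(R,\Lambda^kW\otimes R')
=\frac1{|G|}\sum_{g\in G}\det(1-g|W)\,\overline{\tr(g|R)}\,\tr(g|R').
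\end{equation}
A class lies in the radical if its character vanishes at all $g$ with $W^g=0$.
This applies to every class induced from the stabilizer of a nonzero vector.

\begin{lem}\label{lem:b}
There are a decomposition $R(G)=R_{\leqslant1}\oplus R_2$, a basis of $R_2$, and
a bilinear form $b:R(G)\times R(G)\to\Z$, all preserved by isomorphisms of pairs
$(G,W)$, such that:
\begin{enumerate}
\item $\langle R,R'\rangle=b(R,R')-b(R',R)$;
\item the radical lies in $R_{\leqslant1}$, and $b$ vanishes if either argument
lies in the radical;
\item $b$ vanishes on $R_{\leqslant1}\times R_{\leqslant1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{BKR}, the $G$-Hilbert scheme is a crepant resolution of $W/G$, and the
universal family gives a derived equivalence with $[W/G]$, linear over $W/G$.
This identifies $R(G)$, with its Euler form, with the Grothendieck group of
sheaves supported on the fibre over the origin. Let $D_i$ be the
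two-dimensional components of that fibre. Let $R_2$ have the basis
$p_i=[\oO_{D_i}]$, and let $R_{\leqslant1}$ be generated by sheaves of dimension
at most one. Then $R(G)=R_{\leqslant1}\oplus R_2$.

By Riemann-Roch, $R_{\leqslant1}$ is isotropic and
$\langle p_i,[\oO_C]\rangle=-D_i\cdot C$ for curves $C$ in the fibre. If
$\phi+\sum n_ip_i$ is in the radical, with $\phi\in R_{\leqslant1}$, then the
exceptional divisor $\sum n_iD_i$ has degree zero on all contracted curves. It
vanishes by the negativity lemma \cite[Lem.~3.39]{KM}. It remains to define, for
$\phi\in R_{\leqslant1}$,
\[
b(\phi,-)=0,\qquad b(p_i,\phi)=\langle p_i,\phi\rangle,\qquad
b(p_i,p_j)=\max(\langle p_i,p_j\rangle,0).\qedhere
\]
\end{proof}

\begin{defi}\label{def:eps}
Put $\eps(R)=(-1)^{b(R,R)}$. For a zero-dimensional substack $Z$ of a
3-orbifold, put $\eps(Z)=\prod_x\eps(R_x)$, where $R_x\in R(G_x)$ is the class
of $\oO_Z$ at $x$.
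\end{defi}

The sign $\eps(R)$ does not change if we add an element of the radical, and
\begin{equation}\label{eq:quad}
\eps(R+R')=(-1)^{\langle R,R'\rangle}\eps(R)\eps(R').
\end{equation}
If $W^G\neq0$, the Euler form is zero and $\eps=1$. It follows that
$\eps(Z)=\eps(R)$ for all $Z\in\Hilb^R([W/G])$, whatever $G$ is. In particular
$\eps(Z)$ is locally constant on the Hilbert schemes of any 3-orbifold.

\subsection{Orientations}\label{sec:or}

Let $\X$ be a Calabi-Yau 4-orbifold. Call $x$ a \emph{vertex} if $T_x^{G_x}=0$.
There are finitely many vertices. Call a zero-dimensional sheaf \emph{mobile} if
its support contains no vertex.

We first define $o(F)\in\Or(F)$ for mobile $F$. Let $F=R\otimes\oO_x$ and choose
an invariant decomposition $T_x=W\oplus\C$. Then
$\Ext^2(F,F)=(\Lambda^2T_x\otimes\End R)^{G_x}$, and we put
\begin{equation}\label{eq:o}
o_0(F)=(-1)^{\dim\End_{G_x}R}\big[(\Lambda^2W\otimes\End R)^{G_x}\big],
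\qquad o(F)=\eps(R)\,o_0(F).
\end{equation}
The possible $W$ form a connected family, so the choice does not matter. The
sheaves of class $R$ supported at $x$ form a connected family, as we see by
scaling $B$ in a chart, and the orientation cover is trivial over it. Extend
$o_0$ and $o$ to this family by continuity. For a general mobile sheaf take the
product over its support.

The point is that $o$ remains continuous when points collide or approach a
vertex.

\begin{prop}\label{prop:const}
Let $G\subset SL(V)$ be finite, with $\dim V=4$. All mobile sheaves $F$ on
$[V/G]$ of a given class $R$ have the same orientation $o(F)\in O_R$.
\end{prop}

\begin{proof}
We may assume $F=\bigoplus_xR_x\otimes\oO_x$, where $x$ runs over a finite
$G$-invariant subset of $V$. Thus $B=\sum_xx\otimes\mathrm{id}_{R_x}$. Write
$A=A_R$ and fix an identification $O_R=\{\pm1\}$.

\emph{Step 1: torsion.} The group $\prod_kGL(A^k)$ acts transitively on the exact
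differentials $d$ of the graded vector space $A$. The character
$\kappa(g)=\prod_k\det(g_k)^{(-1)^{k+1}}$ is trivial on stabilizers. So there is
a nowhere vanishing regular function $\tau$, unique up to a scalar, with
$\tau(gdg^{-1})=\kappa(g)\tau(d)$. It is multiplicative, up to a constant, with
respect to a fixed direct sum decomposition. Multiplying $d_k:A^k\to A^{k+1}$ by
$t$ multiplies $\tau$ by $t^{(-1)^k\rk d_k}$. Since $\rk d_k=\rk d_{3-k}$, we get
$\tau(td)=\tau(d)$.

Define $d^\dagger$ by $(da,a')+(-1)^k(a,d^\dagger a')=0$ for $a\in A^k$. Then
$d_{B,B'}^\dagger=d_{B',B}$. If $d$ is exact and self-adjoint, then $dA^1$ is
Lagrangian. Such $d$ exist (see Step 2). By Witt's theorem they form one orbit of
the isometry group $GL(A^0)\times GL(A^1)\times O(A^2)$, on which
$\kappa(g)=\det g_2$. We may therefore normalize $\tau$ so that
$\tau(d)=[dA^1]$ for all self-adjoint exact $d$. Since passing to the inverse
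adjoint of $g$ inverts $\kappa(g)$, we then have $\tau(d)\tau(d^\dagger)=1$ for
all exact $d$. Write $\tau(B,B')=\tau(d_{B,B'})$.

\emph{Step 2: $o_0$ as a limit.} Choose nonzero vectors $v_x\in V^{G_x}$,
equivariantly in $x$, and put $v=\sum_xv_x\otimes\mathrm{id}_{R_x}$. We claim
\begin{equation}\label{eq:limit}
o_0(F)=\lim_{t\to0}\tau(B,B+tv).
\end{equation}
Decompose $A=A_{\rm diag}\oplus A_{\rm off}$ orthogonally, where
$A_{\rm diag}=\Ext^\bullet(F,F)$ consists of the blocks $\End R_x$. On
$A_{\rm off}$ the differential tends to the exact self-adjoint differential
$d_{B,B}$. On $A_{\rm diag}$ it is $t\,v\wedge$, and the factor $t$ does not
affect $\tau$. Let $\rho_k$ be the rank of $v\wedge$ on $A^k_{\rm diag}$.

We have $(v\wedge)^\dagger=-v\wedge$, so changing its sign in degrees $2$ and $3$
makes it self-adjoint. Hence the limit is
$(-1)^{\rho_1+\rho_0}[v\wedge A^1_{\rm diag}]$. The Lagrangian
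$v\wedge A^1_{\rm diag}$ has dimension $\rho_1$ and is complementary to the sum
of the Lagrangians in \eqref{eq:o}. Also $\rho_0=\dim\End F$. So \eqref{eq:limit}
follows from \eqref{eq:lag}.

\emph{Step 3: moving the points.} Let $F'=\bigoplus_yR'_y\otimes\oO_y$ be another
mobile sheaf of class $R$, with operator $B'$. Then $A$ is the sum, over the
$G$-orbits $[x,y]$ of pairs, of the blocks
\[
\big(\Lambda^\bullet V\otimes\Hom(R_x,R'_y)\big)^{K},\qquad K=G_x\cap G_y,
\]
and $d_{B,B'}$ acts on such a block by $(y-x)\wedge$. The torsion of $u\wedge$ on
the block is a nowhere vanishing regular function of $u\in V^K\setminus0$. If
$\dim V^K\geqslant2$, it is constant. If $V^K$ is a line, we call the pair
\emph{special}. Then $V^{G_x}=V^{G_y}=V^K$, so $G_x=G_y=K$. In this case the
function is homogeneous of degree $\langle R_x,R'_y\rangle$, by Step 1.

\emph{Step 4: the case $V^G\neq0$.} Take all $v_x$ equal to one vector $v\in V^G$
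and put $f(t)=\tau(B,B+tv)$. By \eqref{eq:limit} and scale invariance,
$f(0)=o_0(F)$ and $f(\infty)=o_0(R\otimes\oO_0)$. If $\dim V^G\geqslant2$, then
$f$ is constant and all signs $\eps$ equal $1$. If $V^G=\C v\cong\C$, the special
pairs are the pairs of points of $V^G$. So
\[
f(t)=f(\infty)\prod_{x,y\in V^G}(y-x+t)^{\langle R_x,R_y\rangle},\qquad
f(0)=f(\infty)\prod_{\{x,y\}\subset V^G}(-1)^{\langle R_x,R_y\rangle}.
\]
Points outside $V^G$ have $\eps(R_x)=1$ and contribute to $R$ a class in the
radical. By \eqref{eq:quad}, $o(F)=o(R\otimes\oO_0)$ in both cases.

\emph{Step 5: the case $V^G=0$.} We compare $F$ and $F'$. By \eqref{eq:limit},
scaling $B'$ does not change $o(F')$, so we may assume the supports are disjoint.
Put $\gamma_x=R_x-R'_x$. By Step 3,
\[
\frac{\tau(B,tB)\,\tau(B',tB')}{\tau(B,tB')\,\tau(B',tB)}
=\prod_{[x,y]\text{ special}}(1-ty/x)^{\langle\gamma_x,\gamma_y\rangle},
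\]
since both sides equal $1$ at $t=0$. As $t\to1$, the denominator on the left
tends to $1$ and the numerator tends to $o_0(F)o_0(F')$. Using Lemma
\ref{lem:b}(1) and $(1-z)/(1-z^{-1})=-z$, we obtain
\begin{equation}\label{eq:recip}
o(F)\,o(F')=\prod_{[x,y]\text{ special}}(-y/x)^{b(\gamma_x,\gamma_y)}.
\end{equation}
Here the terms with $x=y$ account for the signs $\eps$.

Fix a line $\ell$ containing a special pair. Its nonzero points have a common
stabilizer $H$, with $V^H=\ell$. We show that the pairs on $\ell$ contribute $1$
to \eqref{eq:recip}. The setwise stabilizer of $\ell$ modulo $H$ is cyclic, of
order $r$ say. Let $g$ be a generator, acting on $\ell$ by $\zeta$. It acts on
$R(H)$ preserving the data of Lemma \ref{lem:b} for $(H,V/\ell)$, and
$\gamma_{\zeta x}=g\gamma_x$.

Let $x_i$ represent the $g$-orbits of support points on $\ell$. Put
$\gamma=\sum_i\gamma_{x_i}$ and $\Sigma=1+g+\dots+g^{r-1}$. If $h\in H$ has
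$V^h=\ell$, then $\tr(h|R)=\sum_{x\in\ell}\tr(h|R_x)$, and likewise for $F'$. So
the character of $\Sigma\gamma=\sum_{x\in\ell}\gamma_x$ vanishes at $h$. Hence
$\Sigma\gamma$ lies in the radical. The contribution of $\ell$ is
\[
\prod_{i,j}\prod_{k\in\Z/r}(-\zeta^kx_j/x_i)^{b(\gamma_{x_i},g^k\gamma_{x_j})}
=\zeta^{\beta(\gamma,\gamma)},\qquad
\beta(\gamma,\gamma'):=\sum_{k\in\Z/r}k\,b(\gamma,g^k\gamma')\in\Z/r,
\]
because the total exponents of $-1$ and of each $x_i$ vanish by Lemma
\ref{lem:b}(2).

The $R_2$-component of $\gamma$ is killed by $\Sigma$, and $g$ permutes a basis
of $R_2$. Hence $\gamma=\phi+(1-g)\delta$ with $\phi\in R_{\leqslant1}$, and
$\Sigma\phi=\Sigma\gamma$. Shifting the index $k$ gives
\[
\beta(\gamma,(1-g)\delta)=b(\Sigma\gamma,\delta)=0,\qquad
\beta((1-g)\delta,\phi)=-b(\delta,\Sigma\phi)=0.
\]
Finally $\beta(\phi,\phi)=0$ by Lemma \ref{lem:b}(3). So $\beta(\gamma,\gamma)=0$
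and $o(F)=o(F')$.
\end{proof}

\begin{thm}\label{thm:or}
Let $\X$ be a Calabi-Yau 4-orbifold, not necessarily projective, with an ordering
of its vertices. The schemes $\Hilb^\alpha(\X)$ have orientations $Z\mapsto o(Z)$
with the following properties.
\begin{enumerate}
\item The orientation $o(Z)$ is the product of the orientations of the connected
components of $Z$. These are canonical away from the vertices, and depend on one
independent choice at each vertex.
\item Let $\D\subset\X$ be a smooth divisor pulled back from a Cartier divisor on
$X$, and let $Z\subset\D$. Then $\Ext^2_\D(\oO_Z,\oO_Z)$ embeds in
$\Ext^2_\X(\oO_Z,\oO_Z)$ as a Lagrangian, and
$o(Z)=\eps(Z)\,[\Ext^2_\D(\oO_Z,\oO_Z)]$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider a chart $[V/G]$ at a vertex. Let $F_1$ be mobile of class $P$, and let
$F_0$ be any sheaf of class $R$ with disjoint support. The isomorphism
$\Or(F_0)\otimes\Or(F_1)\cong\Or(F_0\oplus F_1)$ gives a bijection
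\[
\mu_P:O_R\to O_{R+P},\qquad u\mapsto u\otimes o(F_1).
\]
It depends only on $R$ and $P$. Indeed, $o(F_1)$ does so by Proposition
\ref{prop:const}. Moreover $A^2_{R+P}=A^2_R\oplus A^2_P\oplus(U\oplus U^*)$ with
$U=(\Lambda^2V\otimes\Hom(R,P))^G$, and the last summand is oriented by
$U_0\oplus U_0^\perp$, where $U_0\subset U$ is the image of the differential. By
\eqref{eq:lag} only $\dim U_0$ matters, and this is determined by exactness.

The classes of mobile sheaves form a monoid, and $\mu_P\mu_{P'}=\mu_{P+P'}$, as
we see by using sheaves with disjoint supports. Call $R$ and $R_0$ equivalent if
$R+P=R_0+P'$ for some $P,P'$ in this monoid. In each equivalence class choose
$R_0$ and $o_{R_0}\in O_{R_0}$, taking the standard orientation for $R_0=0$.
Define $o_R$ by $\mu_P(o_R)=\mu_{P'}(o_{R_0})$. If also $R+Q=R_0+Q'$, then
$P+Q'=P'+Q$, so $o_R$ is well defined. By construction $\mu_P(o_R)=o_{R+P}$.

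Put $o(F)=o_R$ for $F$ of class $R$ supported at the vertex. For an arbitrary
zero-dimensional sheaf on $\X$, take the product over its support. In a chart at
any point, $o(F)\in O_R$ is now constant. At a vertex this holds by construction,
and elsewhere by Proposition \ref{prop:const}. Hence $o$ is continuous. Define
$o(Z)=(-1)^{\chi(\oO_Z)}o(\oO_Z)$. This satisfies (1).

For (2) we may assume $Z$ is supported at one point. There $\D$ is cut out by an
invariant function. So there is a chart with $V=W\oplus\C v$, where $v\in V^G$,
and $\D=[W/G]$. Put $A^k_\D=(\Lambda^kW\otimes\End R)^G$. Since $B\in A^1_\D$, we
have a splitting of complexes
\begin{equation}\label{eq:split}
A^\bullet_R=A^\bullet_\D\oplus v\wedge A_\D^{\bullet-1}.
\end{equation}
So $\Ext^2_\D$ embeds as a Lagrangian. Its preimage in $A^2_R$ is
$\ker(d|A^2_\D)\oplus v\wedge dA^0_\D$, which meets $A^2_\D$ in codimension
$\dim dA^0_\D=\dim\End_GR-\chi(\oO_Z)$. Now apply \eqref{eq:lag} and
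\eqref{eq:o}.
\end{proof}

\subsection{Reduction to a divisor}

From now on we use these orientations. The following is an orbifold version of
Park's Lefschetz principle \cite{Pa}, with the signs determined. The
specialization argument in the proof is a variant of the standard one \cite{KKP}.

\begin{prop}\label{prop:lef}
Let $\X$ be a projective Calabi-Yau 4-orbifold, let $\D$ be as in Theorem
\ref{thm:or}(2), and let $L=\oO(\D)$. Let
$\iota:\N\hookrightarrow\M=\Hilb^\alpha(\X)$ be the scheme of substacks of $\D$,
with its three-dimensional Donaldson-Thomas virtual class. Then
\[
e(L^{[\alpha]})\cap[\M]^{\vir}=\iota_*\big(\eps\cdot[\N]^{\vir}\big).
\]
\end{prop}

\begin{proof}
As in \cite[Prop.~2.4]{CK}, the equation of $\D$ gives a section $s$ of
$\V=L^{[\alpha]}$ with zero scheme $\N$. We may assume $\N\neq\varnothing$. Then
$\chi(\alpha,\alpha)=0$ by \eqref{eq:split}. So a self-dual resolution
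$E_0\to E\to E_0^*$ of $\mathbb T$ satisfies $\rk E_0-\frac12\rk E=\rk\V$.

Let $\mathbf N$ be the derived enhancement of $\N$ given by quotients of
$\oO_\D$, and let $\mathbf N'\subset\mathbf M$ be the derived zero locus of $s$.
Push-forward of sheaves gives $\mathbf N\to\mathbf N'\to\mathbf M$. Denote by
$\mathfrak N$ the cone stacks $h^1/h^0$ of the tangent complexes. We get
\[
\mathfrak C_\N\subset\mathfrak N_{\mathbf N}\xrightarrow{\ j\ }
\mathfrak N_{\mathbf N'}\xrightarrow{\ \rho\ }\mathfrak N_{\mathbf M}|_\N,
\]
where $\rho$ is a $\V$-torsor \cite[Prop.~2.7]{BF1}. The map $j$ is bijective on
tangent spaces. By Theorem \ref{thm:or}(2), $\rho j$ is injective on obstruction
spaces. So $j$ is a closed embedding \cite[Prop.~2.6]{BF1}.

We first show that
\begin{equation}\label{eq:cones}
[\mathfrak C_\N]=\rho^*s^![\mathfrak C_\M]\quad\text{in }
A_*\big(\rho^{-1}(\mathfrak C_\M|_\N)\big).
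\end{equation}
Embed $\M$ in a smooth variety $\A$ to which $\V$ and $s$ extend. (First extend
$\V$, using the product of a projective space and a Grassmannian, and then pass
to the total space.) Then $\rho^{-1}(\mathfrak C_\M|_\N)$ is the quotient of
$C_{\M/\A}|_\N\times_\N\V$ by $T_\A$, and $\mathfrak C_\N$ is the quotient of its
subcone $C_{\N/\A}$. Pull-back along affine bundles is bijective on Chow groups
\cite{Kr}. So \eqref{eq:cones} amounts to $0_\V^![C_{\N/\A}]=s^![C_{\M/\A}]$.

Let $J$ be the ideal of $\M$ in $\A$ and consider the deformation spaces
\[
\Gamma=\Spec\oO_\A[t,J/t],\qquad
\Gamma'=\Spec\oO_\A[t,J/t,s/t]\subset\Gamma\times_\A\V .
\]
Their fibres at $t=0$ are $C_{\M/\A}$ and $C_{\N/\A}$. The classes
$0^!_\V[\Gamma']$ and $s^![\Gamma]$ on $\Gamma\cap\{s=0\}$ agree over $t\neq0$.
Hence they have the same Gysin restriction to $t=0$. As Gysin maps commute,
\eqref{eq:cones} follows.

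For $Z\in\N$, let $\Lambda_Z\subset E_Z$ be the Lagrangian lifting
$\Ext^2_\D(\oO_Z,\oO_Z)$. Locally the $\Lambda_Z$ are the images of a map of
vector bundles, namely the sum of $E_0\to E$ and a representative of $\rho j$.
They have constant dimension, so they form a subbundle $\Lambda$ over
$\N_{\rm red}$. There $\mathfrak N_{\mathbf N}\subset\rho^{-1}[\Lambda/E_0]$.

Both of these stacks are smooth over $\N_{\rm red}$ with irreducible fibres of
dimension zero. For the first this is Serre duality on $\D$, as $K_\D$ is trivial
near $Z$. For the second it is the rank identity above. So the two stacks are
equal.

By definition, $[\mathfrak C_\N]\in A_*(\mathfrak N_{\mathbf N})$ is the
pull-back of $[\N]^{\vir}$. Since $\rho^*$ is injective, \eqref{eq:cones} gives
$s^![\mathfrak C_\M]=p_\Lambda^*[\N]^{\vir}$ in $A_*(\mathfrak Q|_\N)$. Apply
$\sqrt{0^!}$. By \eqref{eq:sqrt} and Theorem \ref{thm:or}(2) we get
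$s^![\M]^{\vir}=\eps\cdot[\N]^{\vir}$.
\end{proof}

\subsection{Zero-dimensional invariants of 3-orbifolds}

Let $\Y$ be a connected projective 3-orbifold, not necessarily Calabi-Yau. Its
canonical bundle descends to a line bundle $K$ on $Y$. Its strata are points,
curves and one open stratum. Put $n_S=1$ for a point and
$n_S=\chi(S)+K\cdot\overline S$ for a curve. Define $n_S$ for the open stratum by
\begin{equation}\label{eq:PH}
\sum_S\frac{n_S}{|G_S|}=\int_\Y c_3(T_\Y\otimes K).
\end{equation}
Here $\sZ_S$ denotes the series of $G_y\subset SL(T_y)$, for $y\in S$.

\begin{thm}\label{thm:three}
We have
$\sum_\alpha q^\alpha\deg\big(\eps\cdot[\Hilb^\alpha(\Y)]^{\vir}\big)
=\prod_S\sZ_S^{\,n_S}$.
\end{thm}

\begin{proof}
Put $\W=T_\Y\otimes K$. We localize the invariants to the zeros of a continuous
section of $\W$. In Steps 1 and 2, $\Y$ need not be projective.

\emph{Step 1: cosections.} Let $\M=\Hilb^\alpha(\Y)$, with obstruction sheaf
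$\mathrm{Ob}$. Any surjection $E\to\mathrm{Ob}$ from a vector bundle determines
an obstruction cone $C\subset E$ of pure dimension $\rk E$, with
$[\M]^{\vir}=0_E^![C]$. Its formation commutes with \'etale pull-back and with
surjections $E'\to E$ \cite[Sect.~2.1]{Be}.

An element $w\in H^0(\W|_Z)$ acts on $I_Z$ by differentiation. This gives an
element of
\[
\Hom(I_Z,\oO_Z\otimes K)=\Ext^1(\oO_Z,\oO_Z\otimes K)=\Ext^2(\oO_Z,\oO_Z)^*.
\]
The construction works in families and gives a pairing
$\W^{[\alpha]}\otimes\mathrm{Ob}\to\oO_\M$. Every local cosection
$\mathrm{Ob}\to\oO$ vanishes at all points of the obstruction cone
\cite[Sect.~4]{KL}. Hence each $w$ defines a linear form on $E_Z$ which vanishes
on $C_Z$.

This form is nonzero if $w(y)\neq0$ for some $y\in Z$. Otherwise $I_Z$ would
locally be preserved by a derivation $\partial$ which does not vanish at $y$.
Take $f$ with $f(y)=0$ and $\partial f(y)\neq0$. For large $k$ we have
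$f^k\in I_Z$, while $\partial^k(f^k)$ is a unit at $y$, a contradiction.

\emph{Step 2: local invariants.} Let $U\subset Y$ be open in the analytic
topology, and let $w$ be a continuous section of $\W$ over $U$ with compact zero
set. Let $\M_U\subset\M$ be the open set of substacks supported in $U$. Fix a
Hermitian metric on $\W$. Call a continuous section $\widetilde w$ of
$\W^{[\alpha]}$ over $\M_U$ \emph{adapted} if there is a compact
$\Gamma\subset U$ with
\[
\operatorname{Re}\big(\widetilde w(Z)(y),w(y)\big)>0\qquad
\text{for all }Z\in\M_U,\ y\in Z\setminus\Gamma .
\]
Adapted sections form a convex set.

They exist for any compact neighbourhood $\Gamma$ of the zeros of $w$. Indeed,
given $Z_0$, choose an element of $H^0(\W|_{Z_0})$ with value $w(y)$ at each
point $y$ of $Z_0$. Any continuous extension satisfies the inequality for $Z$
near $Z_0$. Now use a partition of unity.

By Step 1, $\widetilde w$ gives a continuous linear form $\sigma$ on $E|_{\M_U}$
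which vanishes on $C$. It is nonzero outside the set of substacks supported in
$\Gamma$, which is compact by properness of the Hilbert-Chow morphism. Choose a
continuous section $\xi$ of $E|_{\M_U}$ with $\operatorname{Re}\sigma(\xi)>0$
outside a compact set, for instance a Hermitian dual of $\sigma$. Then $\xi$
meets $C$ in a compact set, so its topological intersection number with the cycle
$\eps[C]$ is defined.

By convexity, this number is independent of $\xi$ and $\widetilde w$. It is
independent of $E$, since any two choices are dominated by a third. Let
$\mathsf I(U,w)$ be the generating series of these numbers over all $\alpha$. It
has the following properties.
\begin{enumerate}
\item[(i)] It is unchanged if we shrink $U$ to a neighbourhood of the zeros of
$w$, since $\Gamma$ can be taken small. In particular it equals $1$ if $w$ has no
zeros.
\item[(ii)] It is unchanged by homotopies of the metric, and by homotopies of $w$
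whose zeros stay in a compact set. To see this, carry out the construction over
$\M_U\times[0,1]$.
\item[(iii)] It can be computed on any \'etale $Y'\to Y$ to which $U$ lifts.
Indeed, on the open set of substacks of $\Y\times_YY'$ which embed in $\Y$, the
map of Hilbert schemes is \'etale and identifies the obstruction theories.
\item[(iv)] $\mathsf I(U_1\sqcup U_2,w)=\mathsf I(U_1,w)\,\mathsf I(U_2,w)$.
Indeed, taking the union of two disjoint substacks is an \'etale map which pulls
the obstruction theory back to the direct sum. So $E$, $C$, $\widetilde w$ and
$\xi$ can be taken to be products, and $\eps$ is multiplicative.
\end{enumerate}
If $U=Y$ is projective, $\mathsf I(Y,w)$ is the left-hand side of the theorem.

\emph{Step 3: standard zeros.} On $[W/G]$ trivialize $K$ by a constant volume
form, so that $\W$ is the tangent bundle. Let $w_+=(x_1,x_2,x_3)$ be the Euler
field. We claim that $\mathsf I(W/G,w_+)=\sZ_G$.

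The obstruction theory of $\M=\Hilb^R([W/G])$ is symmetric, so
$\mathrm{Ob}\cong\Omega_\M$. Take $\widetilde w(Z)=w_+|_Z$. Up to a constant,
which we absorb in this isomorphism, $\sigma$ is contraction with the vector
field of the scaling action on $\M$. The traces of $x_i^k$ on $\oO_Z$, for
$1\leqslant k\leqslant\dim R$, are homogeneous functions $f_1,\dots,f_l$ of
degrees $d_j>0$, and they define a proper map to $\C^l$. Use them to embed $\M$
as a closed subscheme of $\A=\mathbb P^N\times\C^l$. Take $E=T^*\A|_\M$ and
$\xi=\partial\varphi$, where $\varphi=\sum|f_j|^2$. Then
$\sigma(\xi)=\sum d_j|f_j|^2$ is positive outside a compact set.

By \cite[Sect.~4]{Be}, $[C]$ is the characteristic cycle of the Behrend function
in $T^*\A$. Kashiwara's index theorem \cite[Thm.~9.5.3]{KS} applies to a proper,
bounded below, real analytic function whose differential meets the microsupport
in a compact set. It states that the intersection number of this differential
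with the characteristic cycle is the Euler characteristic. As $\nu$ is invariant
under scaling, the hypothesis holds, and $\xi\cdot[C]=\chi(\M,\nu)$. This proves
the claim.

Suppose that $G$ acts only on $x_2,x_3$, and put $w_-=(\bar x_1,x_2,x_3)$. Write
$x_1=u+iv$ and consider $w_t=(u^2-t+iv,x_2,x_3)$ for $-1\leqslant t\leqslant1$.
The section $w_{-1}$ has no zeros. The section $w_1$ has two, locally homotopic
to translates of $w_+$ and $w_-$. By (i)--(iv),
$\mathsf I(W/G,w_-)=\sZ_G^{-1}$.

\emph{Step 4: a global section.} At each point, $\Y$ and $[T_y/G_y]$ have a
common \'etale neighbourhood, which we use for coordinates. On a small closed
ball around each zero-dimensional stratum put $w=w_+$.

On a one-dimensional stratum $S$, the invariant part of $\W$ is the line bundle
$T_S\otimes K$. Near the punctures of $S$ we already have a section. It extends
over the normalization of $\overline S$ with a simple zero at each puncture,
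since $x\partial_x=rz\partial_z$ for $z=x^r$. Extend it over $S$ with finitely
many zeros, each of the form $x_1$ or $\bar x_1$. By the Poincar\'e-Hopf theorem
their signed number is $n_S$. On a small closed ball around each such zero,
extend the section by $w_+$ or $w_-$.

Now extend $w$ continuously to $Y$. The remaining zeros form a compact subset of
the open stratum, where we perturb $w$ to make them non-degenerate. Each is then
locally homotopic to $w_+$ or $w_-$. Their signed number is given by
\eqref{eq:PH}, by the Poincar\'e-Hopf theorem for orbifolds. The theorem follows
from Steps 2 and 3.
\end{proof}

The same proof works with the signs $\eps$ omitted on both sides.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Orientability is Theorem \ref{thm:or}. Assume first that $L$ is very ample, and
put $h=c_1(L)$. Let $D\in|L^k|$ be general, with preimage $\D\subset\X$. By
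Bertini's theorem, $\D$ is smooth and connected and avoids the vertices, and $D$
pulls back to a smooth divisor on each $\widetilde S$, transverse to the
boundary. The logarithmic and orbifold Gauss-Bonnet formulae give
\begin{equation}\label{eq:GB}
\chi(S\cap D)=\int_{\widetilde S}\frac{kh}{1+kh}\,
c\big(T_{\widetilde S}(-\log\Delta)\big),\qquad
\sum_S\frac{\chi(S\cap D)}{|G_S|}=\int_\X\frac{kh}{1+kh}\,c(T_\X).
\end{equation}
Compare the terms linear in $k$. We see that $e_S(L)$ is independent of
$\widetilde S$, and that
\begin{equation}\label{eq:rel}
\sum_{\dim S>0}\frac{e_S(L)}{|G_S|}=\int_\X h\,c_3(\X).
\end{equation}
Both statements extend to all $L$ by linearity.

Now take $k=1$, so that $K_\D=L|_\D$. The strata of $D$ are the connected
components of the $S\cap D$, and the series attached to them is $\sZ_S$. Let
$n'_S$ be the sum of their exponents in Theorem \ref{thm:three}. By that theorem
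and Proposition \ref{prop:lef}, $\DT_4(\X,L)=\prod_S\sZ_S^{\,n'_S}$.

If $\dim S=1$, then $n'_S=|S\cap D|=e_S(L)$. If $\dim S=2$, then
$n'_S=\chi(S\cap D)+\int_{\widetilde S}h^2=e_S(L)$ by \eqref{eq:GB}. Since
$c_1(\X)=0$, we have as in \cite{CK}
\[
\int_\D c_3(T_\D\otimes K_\D)=\int_\X h\,\frac{c(T_\X\otimes L)}{1+2h}
=\int_\X h\,c_3(\X).
\]
So \eqref{eq:PH} and \eqref{eq:rel} give $n'_S=e_S(L)$ for the open stratum too.
This proves the formula for very ample $L$.

For arbitrary $L$, choose an ample $H$ on $X$. The class $1-[H]\in K^0(X)$ is
nilpotent, and $E\mapsto E^{[\alpha]}$ is additive. Hence the Chern character of
$(L\otimes H^k)^{[\alpha]}$ is polynomial in $k$. Its rank is constant, so its
Euler class is polynomial in $k$ as well. Thus, for $L\otimes H^k$, the
coefficient of $q^\alpha$ on each side of the formula is a polynomial in $k$. The
orientations do not depend on $k$, so these polynomials agree for $k\gg0$, and
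hence for $k=0$. \qed

\begin{rmk}
The formula fails for line bundles on $\X$ which do not descend to $X$. Let $\X$
be a general hypersurface of degree $12$ in $\mathbb P(1,1,1,1,4,4)$ and let
$L=\oO(1)$. Let $Z=B\Z_4$ be one of its three orbifold points, of class $\alpha$.
Then $\Hilb^\alpha(\X)$ is a reduced point with zero obstruction space, and
$L^{[\alpha]}=0$. So the integral is $\pm1$. But $\chi(\alpha,\alpha)=2$, so
$q^\alpha$ occurs in no product of powers of the $\sZ_S$.
\end{rmk}

\section{The toric case}\label{sec:toric}

\subsection{Vertex formalism}

Let $G\subset T$ be finite. By \cite[Lem.~3.1, 3.6]{CK}, the $T$-fixed points of
the schemes $\Hilb^R([V/G])$ are the subschemes $Z_\pi\subset V$ given by solid
partitions $\pi\subset\Z_{\geqslant0}^4$, and their tangent spaces have no zero
weights. The \emph{colour} of a box $a\in\pi$ is the character of $G$ on the
monomial $x^a$. Let $R_\pi$ be the sum of the colours. The localization formula
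\cite[Thm.~7.1]{OT} gives
\[
\mathsf V_G(m)=\sum_\pi L_\pi(m)\,\mathsf w_\pi\,q^{R_\pi},
\]
where
\[
\mathsf w_\pi=\frac{\sqrt{e_T}\big(\Ext^2(\oO_{Z_\pi},\oO_{Z_\pi})^G\big)}
{e_T\big(\Ext^1(\oO_{Z_\pi},\oO_{Z_\pi})^G\big)},\qquad
L_\pi(m)=\prod_{a\in\pi\text{ of trivial colour}}(m-a\cdot\lambda).
\]
Here $\sqrt{e_T}$ is the half Euler class for the orientation $o(Z_\pi)$. The
coefficient of $q^R$ is homogeneous of degree $\frac12\chi(R,R)$. Put
$\mathsf F_G(m)=\log\mathsf V_G(m)$. Its coefficients are polynomials in $m$
without constant term. By Theorem \ref{thm:or}(1), the series of any toric
Calabi-Yau 4-orbifold is the product of the series $\mathsf V$ of its fixed
points.

We determine $\mathsf F_G$ from its poles and zeros, following the strategy of
\cite[II]{MNOP}, which is also used in \cite{CZZ,KR,Liu}.

\begin{lem}\label{lem:poles}
Let $\X$ be a toric Calabi-Yau 4-orbifold and $T'\subset T$ a subtorus with Lie
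algebra $\{\mu=0\}$. If $X^{T'}$ is proper, then the localized integral of any
class in $A_*^T(\Hilb^\alpha(\X))$ has no pole along $\mu=0$. In particular,
$\mathsf F_G$ has poles only along the hyperplanes $\lambda_i=0$.
\end{lem}

\begin{proof}
A $T'$-fixed substack is supported on $X^{T'}$, so $\Hilb^\alpha(\X)^{T'}$ is
proper. By the localization theorem, every class comes from this locus after
inverting linear forms not proportional to $\mu$.
\end{proof}

\begin{lem}\label{lem:zero}
If $r_3=r_4=1$, then $\mathsf F_G$ vanishes along $\lambda_3+\lambda_4=0$.
\end{lem}

\begin{proof}
Let $R\neq0$. As in \cite{KR}, consider the smooth variety of pairs consisting of
$B\in A^1_R$ and a cyclic vector in $R^G$, modulo $\Aut_G(R)$. The Hilbert scheme
is the zero locus of the isotropic section $B^2$ of the bundle with fibre
$A^2_R$. Orient this bundle by the constant value of $o(Z)$ in $O_R$. The
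resulting virtual class has the same tangent spaces and oriented obstruction
spaces as before, hence the same fixed point contributions $\mathsf w_\pi$.

Commutators are traceless, so $B^2$ lies in the orthogonal complement of the
non-degenerate subbundle spanned by $(e_1\wedge e_2)\otimes\mathrm{id}$ and
$(e_3\wedge e_4)\otimes\mathrm{id}$. Therefore the coefficient of $q^R$ in
$\mathsf V_G$ is $\pm(\lambda_3+\lambda_4)$ times the corresponding integral for
that complement. By Lemma \ref{lem:poles}, the latter has no pole along
$\lambda_3+\lambda_4=0$.
\end{proof}

\begin{lem}\label{lem:red}
If $r_4=1$, then setting first $m=\lambda_4$ and then $\lambda_4=0$ turns
$\mathsf V_G(m)$ into $\sZ_4$.
\end{lem}

\begin{proof}
We argue as in \cite[Thm.~3.13]{CK}. We have $L_\pi(\lambda_4)=0$ unless $Z_\pi$
lies in $\D=\{x_4=0\}$. In that case, \eqref{eq:split} and Theorem
\ref{thm:or}(2) give
\[
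L_\pi(\lambda_4)\,\mathsf w_\pi=\eps(R_\pi)\,
\frac{e_T(\Ext^2_\D(\oO_{Z_\pi},\oO_{Z_\pi}))}
{e_T(\Ext^1_\D(\oO_{Z_\pi},\oO_{Z_\pi}))}.
\]
For the torus $\{t_4=1\}$, these two spaces are dual and have no zero weights. So
at $\lambda_4=0$ the quotient is $(-1)^{\dim\Ext^1_\D}$, which is the value of
the Behrend function \cite[Thm.~3.4, Lem.~4.1]{BF2}. Summing over the fixed
points gives $\sZ_4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:toric}}

Put
\[
\Theta_G=\mathsf F_G(m)-\sum_{i=1}^4\frac m{r_i\lambda_i}\log\sZ_i .
\]
We show by induction on $|G|$ that the coefficients of $\Theta_G$ are
polynomials.

\emph{Step 1: compactifying an axis.} The variety $V/G$ is the toric variety of
the cone $\langle e_1,e_2,e_3,e_4\rangle$ in the lattice
$N=\{u\in\Q^4:e^{2\pi iu}\in G\}$. The coordinate sum is integral on $N$, and the
fourth coordinate maps $N$ onto $r_4^{-1}\Z$. Choose $e_4'\in N$ with fourth
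coordinate $-1/r_4$ and coordinate sum $1$. Adding the cone
$\langle e_1,e_2,e_3,e_4'\rangle$ gives a toric Calabi-Yau orbifold $\X'$, whose
coarse space has an affine toric morphism to $\mathbb P^1$.

The new chart is $[\C^4/G']$, where
$G'=N/\langle e_1,e_2,e_3,e_4'\rangle\cong G_4$ fixes the fourth axis. Its
fourth tangent weight is $-\mu$, with $\mu=r_4\lambda_4$. Its other weights are
congruent to $\lambda_1,\lambda_2,\lambda_3$ modulo $\mu$. The two fourth axes
form a complete curve, which is the fixed locus of $\{t_4=1\}$.

Line bundles on $[V/G]$ extend to $\X'$, so $R(G)$ embeds in the group of
numerical classes on $\X'$. Moving a point along the curve shows that a
representation of $G'$ at the new fixed point has the class of the induced
representation of $G$.

For $k\in\Z$, the pull-back of $\oO_{\mathbb P^1}(k)$ can be given the weights
$m+k\mu$ and $m$ at the old and new fixed points. Let $\mathsf F'(m)$ be the
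series $\mathsf F_{G'}(m)$ of the new chart. By Lemma \ref{lem:poles},
\begin{equation}\label{eq:glue}
\mathsf F_G(m+k\mu)+\mathsf F'(m)\quad\text{has no pole along }\mu=0 .
\end{equation}

\emph{Step 2: the poles.} Let $f(m)$ be a coefficient of $\mathsf F_G$, with a
pole of order $p$ along $\mu=0$. Since $f(0)=0$, the difference
$f(m+\mu)-f(m)$ has a pole of order exactly $p-1$. By \eqref{eq:glue} for
$k=0,1$ we get $p\leqslant1$.

If $r_4>1$, the induction hypothesis applies to $G'$. It shows that
$\mathsf F'(m)+\frac m\mu\log\sZ_4$ has no pole along $\mu=0$. By \eqref{eq:glue}
with $k=0$, neither has $\Theta_G$. The same holds for the other axes. So the
poles of $\Theta_G$ are at most simple, and lie along $\lambda_j=0$ for $j$ in
$J=\{j:r_j=1\}$. If $J$ is empty, the induction step is complete.

\emph{Step 3: the case $J\neq\varnothing$.} Say $4\in J$. Now $V^G\neq0$, so
$\chi(R,R)=0$ for all $R$. Each coefficient of $\Theta_G$ has the form
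$P/\prod_{j\in J}\lambda_j$, with $P$ homogeneous of degree $|J|$ and divisible
by $m$.

The polynomial $P$ is also divisible by $\lambda_i+\lambda_j$ for distinct
$i,j\in J$. To see this, let $3,4\in J$. Then $\sZ_3=\sZ_4$, $\sZ_1=\sZ_2$ and
$r_1=r_2$. So the sum subtracted in $\Theta_G$ vanishes along
$\lambda_3+\lambda_4=0$, and so does $\mathsf F_G$ by Lemma \ref{lem:zero}.

We have $|J|\in\{1,2,4\}$. After reordering, $P$ is therefore a constant multiple
of
\[
m,\qquad m(\lambda_3+\lambda_4),\qquad
m(\lambda_1+\lambda_2)(\lambda_1+\lambda_3)(\lambda_2+\lambda_3),
\]
respectively. In each case $\Theta_G=c\,m\sum_{j\in J}\lambda_j^{-1}$ for a
series $c$ with rational coefficients. Setting $m=\lambda_4$ and then
$\lambda_4=0$ gives $c=0$, by Lemma \ref{lem:red}. So $\Theta_G=0$, and the
induction is complete.

\emph{Step 4: conclusion.} The series $\mathsf P_G=\exp\Theta_G$ has polynomial
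coefficients and equals $1$ at $m=0$. By the four-dimensional analogue of
\eqref{eq:euler}, representations induced from the $G_i$ lie in the radical of
$\chi(-,-)$. Hence the coefficient of $q^R$ in $\mathsf P_G$ is homogeneous of
degree $\frac12\chi(R,R)$. For $R\neq0$ it is divisible by $m$, so it vanishes
unless $\chi(R,R)>0$. As induced classes lie in the radical, multiplying
$\prod_i\sZ_i^{m/(r_i\lambda_i)}$ by $\mathsf P_G$ does not change the
coefficients with $\chi(R,R)\leqslant0$.

If $V^G\neq0$, then $\mathsf P_G=1$ by Step 3. If $V^G=0$, the trivial
representation has $\chi(R,R)\geqslant2$. Its coefficient in $\mathsf V_G$ is
$\pm m\sqrt{e_T}((\Lambda^2V)^G)\neq0$, so $\mathsf P_G\neq1$. \qed

\section{Application to counting coloured solid partitions}\label{sec:app}

For abelian groups, $\eps$ cancels the quadratic part of the Behrend sign.

\begin{prop}\label{prop:plane}
Let $H\subset SL_3$ be a finite diagonal group. There is a homomorphism
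$\eta:R(H)\to\{\pm1\}$ such that $\sZ_H=\sum_\xi\eta(R_\xi)\,q^{R_\xi}$, where
$\xi$ runs over all plane partitions.
\end{prop}

\begin{proof}
The scheme $\Hilb^R([W/H])$ is the critical locus of $\tr B_1[B_2,B_3]$ on the
smooth variety of equivariant triples of operators with an invariant cyclic
vector. That variety has dimension
\[
d(R)=\dim R^H+\dim\Hom_H(R,W\otimes R)-\dim\End_HR .
\]
The Hessian at $\xi$ is invariant under the diagonal torus of $SL_3$, and nonzero
weights pair off. So its rank has the parity of its rank on the weight zero
space, which does not depend on $H$.

For trivial $H$ the rank is even, because the tangent space at $\xi$ has
dimension congruent to $|\xi|$ modulo $2$ \cite[Lem.~4.1]{BF2}. Hence, for every
$H$, the Behrend function at $\xi$ is $(-1)^{d(R_\xi)}$. Finally
$d(R+R')-d(R)-d(R')\equiv\langle R,R'\rangle$ modulo $2$. By \eqref{eq:quad},
$\eta(R)=\eps(R)(-1)^{d(R)}$ is a homomorphism.
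\end{proof}

Thus Theorem \ref{thm:toric} evaluates the weighted sum over solid partitions of
any colour content $R$ with $\chi(R,R)\leqslant0$ by counting plane partitions.
Let $\sZ_i^{(1)}$ be the part of $\sZ_i$ coming from plane partitions with
exactly one box of trivial $G_i$-colour. It is a polynomial.

\begin{cor}
The coefficients of $q^R$ in
\[
\sum_\pi\mathsf w_\pi\,q^{R_\pi}\qquad\text{and}\qquad
\exp\Big(\sum_{i=1}^4\frac{\sZ_i^{(1)}}{r_i\lambda_i}\Big)
\]
agree whenever $\chi(R,R)\leqslant0$. If $V^G\neq0$, the two series are equal.
\end{cor}

\begin{proof}
The polynomial $L_\pi(m)$ is monic of degree $\dim R_\pi^G$, and induction
preserves the dimension of the invariants. Take the coefficient of
$m^{\dim R^G}q^R$ in Theorem \ref{thm:toric}.
\end{proof}

\begin{exam}
Let $G=\{\pm1\}$, for which $\C^4/G$ has no crepant resolution. If $\pi$ has
$n_0$ boxes of even degree and $n_1$ of odd degree, then
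$\chi(R_\pi,R_\pi)=8(n_0-n_1)^2$. All $G_i$ are trivial, so
\[
\sum_{\pi:\ n_0=n_1}L_\pi(m)\,\mathsf w_\pi\,q^{|\pi|/2}
=M(-q)^{\frac m2\left(\frac1{\lambda_1}+\frac1{\lambda_2}
+\frac1{\lambda_3}+\frac1{\lambda_4}\right)}.
\]
\end{exam}

\end{document}
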